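\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}\newcommand{\cJ}{\mathcal J}\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cR}{\mathcal R}\newcommand{\fa}{\mathfrak a}\newcommand{\fs}{\mathfrak s}
\newcommand{\Wa}{W_{\mathrm{aff}}}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\re}{Re}
\renewcommand{\thepart}{\Roman{part}}

\title[Crossed products for all blocks of a $p$-adic group]
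{Crossed products for all blocks of a $p$-adic group:\\
from the $C^*$-algebra to the Hecke algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive $p$-adic group. To each connected component $\Theta$ of
its tempered dual we attach a twisted crossed product $B_\Theta$ of the ring of
regular functions on $\C^r\times(\C^\times)^s$ by a finite group. We prove that
$B_\Theta$ describes the corresponding block of the asymptotic Hecke algebra of
Braverman and Kazhdan, and that its completions describe the blocks of the
Schwartz algebra and of the reduced $C^*$-algebra. This strengthens theorems of
Afgoustidis--Aubert and Clare--Crisp. We then show that the derived category of
every Bernstein block has a semiorthogonal decomposition whose pieces are the
derived categories of the algebras $B_\Theta$. It follows that the Hecke algebra
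and the asymptotic Hecke algebra have the same Hochschild homology, cyclic
homology and algebraic $K$-theory. No hypothesis on $G$ or $\Theta$ is needed.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The tempered dual and its algebras}
Let $F$ be a $p$-adic field and $G$ the group of $F$-points of a connected
reductive $F$-group. For a Levi subgroup $M$, let $\cX(M)$ be the complex torus
of unramified characters and $\cX_u(M)$ its maximal compact subgroup. The
components of the tempered dual are indexed by the conjugacy classes
$\Theta=(M,\mathcal O)_G$, where $\mathcal O$ is the $\cX_u(M)$-orbit of a
discrete series representation $\sigma$ of $M$.

Four convolution algebras will concern us:
\[ \cH(G)\subset\cJ(G)\subset\cS(G)\subset C^*_r(G). \]
Here $\cH(G)$ is the Hecke algebra, $\cS(G)$ the Harish-Chandra Schwartz algebra
and $C^*_r(G)$ the reduced $C^*$-algebra. The \emph{asymptotic Hecke algebra}
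$\cJ(G)$ was introduced by Braverman and Kazhdan \cite{BK} as an algebraic form
of $\cS(G)$. It consists of the $f\in\cS(G)$ with the following property: for
every parabolic subgroup $P=MN$ and every discrete series representation
$\sigma$ of $M$, the map $\chi\mapsto I_P(\sigma\otimes\chi)(f)$ extends from
$\cX_u(M)$ to a rational function on $\cX(M)$, regular wherever $\re\chi$ lies in
the closed positive chamber of $P$.\footnote{This is the convention of
\cite{Suzuki}; the negative chamber is used in \cite{BK}. The two versions are
exchanged by $g\mapsto g^{-1}$, and Theorem \ref{main} and Corollary \ref{inv}
hold for both. These papers allow tempered $\sigma$, which gives the same algebra
by induction in stages.}

Each of the three larger algebras is a direct sum of blocks indexed by $\Theta$,
written $\cJ(G,\Theta)$, $\cS(G,\Theta)$ and $C^*_r(G,\Theta)$. The Hecke algebra
has only the coarser decomposition into Bernstein blocks $\cH(G)^\fs$. Finitely
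many $\Theta$ lie over each $\fs$.

\subsection*{Wassermann's theorem and the $p$-adic case: previous work}
For real groups, Wassermann \cite{Wass} showed that $C^*_r(G,\Theta)$ is Morita
equivalent to $C_0(\mathcal O/W'_\sigma)\rtimes R_\sigma$, where
$W'_\sigma\rtimes R_\sigma$ is the Knapp--Stein decomposition at a suitable base
point. Building on Plymen and Leung \cite{Plymen,PL} and on the local results of
Opdam and Solleveld \cite{OS}, Afgoustidis and Aubert \cite{AA} proved a twisted
form of this for $p$-adic groups. They assume that the Weyl group of $\Theta$
fixes a point of $\mathcal O$, and that the Knapp--Stein decomposition there is
compatible with those at all other points. Clare and Crisp \cite{CC} have since
removed both assumptions. They cut $\cX_u(M)$ along the zeros of the Plancherel
density, and show that $C^*_r(G,\Theta)$ is Morita equivalent to a twisted
crossed product over the resulting space.

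The cut space has corners, and the theorem of \cite{CC} is about continuous
functions. Less has been known on the algebraic side. The Iwahori part of
$\cJ(G)$ for split $G$ is Lusztig's ring $J$, which is understood through the
dual group \cite{BO,BDD,BKK}. For general $G$, Suzuki \cite{Suzuki} studied the
formal completions of $\cJ(G)$, classified its simple modules, and proved the
conjecture of Bezrukavnikov, Braverman and Kazhdan \cite[Appendix]{BDD} that
$HH_0(\cH(G))\to HH_0(\cJ(G))$ is bijective. He raised the question of higher
Hochschild homology, which Dawydiak \cite{Daw} has treated for inner forms of
$\mathrm{GL}(n)$.

\subsection*{Our results}
We first show that the crossed-product structure is already present in $\cJ(G)$,
over a smooth variety of a very simple kind. In \S\ref{sec:R} we attach to
$\Theta$ the following data.
\begin{itemize}
\item A variety $Y=\C^r\times T$ of dimension $\dim\cX(M)$, where $T$ is a
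complex torus.
\item A finite group $R$, acting linearly on $\C^r$ and by affine automorphisms
on $T$.
\item A $2$-cocycle $\kappa$ of $R$ with values in the circle group $\T$.
\item An $R$-stable compact subset $Y_u\cong\mathbf a\times T_u$, where
$\mathbf a$ is a product of simplices and $T_u$ is the maximal compact subgroup
of $T$.
\end{itemize}
We add a subscript $\Theta$ when necessary. Put
\[ B=\C[Y]\rtimes_\kappa R,\qquad B^\infty=C^\infty(Y_u)\rtimes_\kappa R,\qquad
B^0=C(Y_u)\rtimes_\kappa R . \]
Let $U$ be an open normal subgroup of a fixed special maximal compact subgroup.
Call $U$ \emph{small} (for $\fs$, or for any $\Theta$ over $\fs$) if every
irreducible representation in the block $\fs$ has nonzero $U$-fixed vectors. A
superscript $U$ on a convolution algebra denotes the $U$-biinvariant part.

\begin{theo}\label{main}
Let $\Theta$ be any component of the tempered dual of $G$.
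\begin{enumerate}[\rm(a)]
\item For each small $U$ there is a finitely generated projective generator
$\Delta^U$ of the category of right $B$-modules, with compatible isomorphisms
\begin{gather*}
\cJ(G,\Theta)^U\cong\End_B(\Delta^U),\qquad
\cS(G,\Theta)^U\cong\End_{B^\infty}(\Delta^U\otimes_BB^\infty),\\
C^*_r(G,\Theta)^U\cong\End_{B^0}(\Delta^U\otimes_BB^0).
\end{gather*}
Thus the three blocks are Morita equivalent to $B$, $B^\infty$ and (strongly)
$B^0$.
\item If $G$ is not compact modulo its centre, then
\[ \cJ(G,\Theta)\cong M_\infty(B),\qquad \cS(G,\Theta)\cong M_\infty(B^\infty),
\qquad C^*_r(G,\Theta)\cong B^0\otimes\mathfrak K . \]
\end{enumerate}
\end{theo}

Here $M_\infty$ denotes matrices with finitely many nonzero entries, and
$\mathfrak K$ the compact operators on $\ell^2$. The $C^*$-algebraic Morita
equivalence in (a) is essentially the theorem of Clare and Crisp, with
$\mathbf a\times T_u$ in place of a piece of their cut torus.

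\subsection*{On the Hecke algebra}
A Bernstein block is indecomposable, so Theorem \ref{main} cannot hold for
$\cH(G)$ as it stands. Our second theorem says that it does hold once direct sums
are replaced by semiorthogonal decompositions.

Write the cuspidal support of $\sigma$ as a unitary supercuspidal representation
twisted by a real exponent $\lambda$, and put $a(\Theta)=\|\lambda\|$. Fix $\fs$
and a small $U$. Number the components over $\fs$ so that
$a(\Theta_1)\ge\dots\ge a(\Theta_n)$. The block $\fs$ is the module category of
$H=(\cH(G)^\fs)^U$, and Theorem \ref{main} provides $(H,B_j)$-bimodules
$\Delta_j$, where $B_j=B_{\Theta_j}$. We write $D^b$ for the bounded derived
category of finitely generated left modules.

\begin{theo}\label{sod}
Let $\fs$ be any Bernstein block of $G$.
\begin{enumerate}[\rm(a)]
\item The functors $\Phi_j=\Delta_j\otimes_{B_j}-\colon D^b(B_j)\to D^b(H)$ are
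fully faithful and give a semiorthogonal decomposition
\[ D^b(H)=\big\langle D^b(B_1),\dots,D^b(B_n)\big\rangle . \]
That is, their images generate $D^b(H)$, and $\Hom(\Phi_iC,\Phi_jC')=0$ for
$i>j$.
\item These functors give a bijection from the simple modules of $\prod_jB_j$
onto the Langlands standard modules in $\fs$.
\item There are two-sided ideals $H=H_0\supset H_1\supset\dots\supset H_n=0$ and
bimodule isomorphisms $H_{j-1}/H_j\cong\Delta_j\otimes_{B_j}N_j$, where $N_j$ is
a $(B_j,H)$-bimodule, finitely generated and projective over $B_j$.
\end{enumerate}
\end{theo}

\begin{coro}\label{inv}
The inclusion $\cH(G)\subset\cJ(G)$ induces isomorphisms, in all degrees, on
Hochschild homology, cyclic homology and algebraic $K$-theory. Moreover
\[ K_*(\cH(G))\cong\bigoplus_\Theta
K_*\big(\C[T_\Theta]\rtimes_{\kappa}R_\Theta\big),\qquad
K^{\mathrm{top}}_*(C^*_r(G))\cong\bigoplus_\Theta
K^{\mathrm{top}}_*\big(C(T_{\Theta,u})\rtimes_{\kappa}R_\Theta\big). \]
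\end{coro}

This settles Suzuki's question for all $G$. That $HH_*(\cH(G))$ decomposes
according to the components $\Theta$ was found by Solleveld \cite{SolHH}, who
also obtained a different formula for $K_*^{\mathrm{top}}(C^*_r(G))$, in terms of
Bernstein tori \cite{SolK}. Theorem \ref{sod}(c) is an analogue, for arbitrary
blocks, of Lusztig's filtration of an affine Hecke algebra by two-sided cells.
Related stratifications were obtained by Koenig and Xi \cite{KX} for affine Hecke
algebras of type $A$, and by Kato \cite{Kato} for extension algebras of geometric
origin.

In \S\ref{sec:Sp} we determine $B_\Theta$ for every component of
$\mathrm{Sp}(2n,F)$. For instance, the unramified principal series, where the
assumptions of \cite{AA} fail, gives $\C[x_1,\dots,x_n]\rtimes\Z/2\Z$, the
generator changing the sign of $x_n$.

The proofs go as follows. We glue the families $I_P(\sigma\otimes\chi)$, each
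taken near its own positive chamber, into one algebraic vector bundle on
$\cX(M)$. The zeros of the Plancherel density are the mirrors of an affine Weyl
group. We divide by that group instead of cutting along its mirrors; the quotient
is smooth, and the bundle descends to it. Theorem \ref{sod} then reduces to a
dimension count in Jacquet modules, together with a vanishing theorem of Meyer
\cite{Meyer}. The ordering by $a(\Theta)$ is borrowed from Solleveld's refinement
of the Langlands classification \cite{SolHP}.

\part{Crossed-product structure of an arbitrary block}

\section{Normalized intertwining operators and a vector bundle}

\subsection{Notation}
Fix a maximal split torus $A_0$ and a special maximal compact subgroup $K$ in
good position relative to it. All Levi subgroups will contain $A_0$. The spaces
$\fa_M^*=X^*(M)\otimes\mathbb R$ are subspaces of $\fa_0^*$, which carries a
Weyl-invariant inner product. For $z\in\fa^*_{M,\C}$ we have $\chi_z\in\cX(M)$,
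normalized by $\chi_{\xi\otimes s}=|\xi|^s$, and we put $\re\chi_z=\re z$.
Parabolic induction $I_P$ and the Jacquet functor $r_P$ are normalized.

Throughout Part I we fix $(M,\sigma)$ representing $\Theta$, and write
$X=\cX(M)$ and $X_u=\cX_u(M)$. The letters $P,Q$ denote parabolic subgroups with
Levi factor $M$. Let $A_M$ be the split centre of $M$ and $\Sigma(P)$ the set of
reduced roots of $A_M$ in $P$. The sets
\[ X_P^+=\{\chi\in X:(\re\chi,\alpha)\ge0\text{ for all }\alpha\in\Sigma(P)\} \]
cover $X$. We realize all the $I_P(\sigma\otimes\chi)$ on one space $I_P$ of
functions on $K$, equivariant on the left under $P\cap K$.

A reduced root $\alpha$ determines a Levi subgroup $M_\alpha\supset M$, and the
image of $\cX(M_\alpha)$ in $X$ is a subtorus of codimension one. Let
$z_\alpha\colon X\to\C^\times$ be the character with this kernel such that
$|z_\alpha(\chi)|<1$ exactly when $(\re\chi,\alpha)>0$.

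\subsection{Normalization}
We use the following properties of the standard intertwining operators
$J_{Q|P}(\chi)\colon I_P(\sigma\otimes\chi)\to I_Q(\sigma\otimes\chi)$
\cite[\S IV]{Wald}. They are rational in $\chi$, multiplicative along minimal
galleries, and compatible with conjugation by $N_K(M)$. On $X_u$ they satisfy
$J_{Q|P}^*=J_{P|Q}$. If $\Sigma(P)\setminus\Sigma(Q)=\{\alpha\}$, then $J_{Q|P}$
is a function of $z_\alpha$, and $J_{P|Q}J_{Q|P}$ is a nonzero scalar rational
function $j_\alpha$ which depends only on $\pm\alpha$. Up to a positive constant,
$\mu_\alpha=j_\alpha^{-1}$ is the rank-one Plancherel density.

We normalize by Langlands' method. As $j_\alpha\ge0$ on the circle
$|z_\alpha|=1$, the Fej\'er--Riesz lemma gives a unique rational function
$r_\alpha$ of $z_\alpha$ which has no zero or pole in the open unit disc, is
positive at $0$, and satisfies $|r_\alpha|^2=j_\alpha$ on the circle. Uniqueness
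gives $r_{-\alpha}=\overline{r_\alpha}$ on $X_u$, hence
$r_\alpha r_{-\alpha}=j_\alpha$. Therefore the operators
\[ \cR_{Q|P}=\prod_{\alpha\in\Sigma(P)\setminus\Sigma(Q)}r_\alpha^{-1}
\cdot J_{Q|P} \]
satisfy $\cR_{Q'|Q}\cR_{Q|P}=\cR_{Q'|P}$ for all $P,Q,Q'$, and are unitary at the
generic points of $X_u$. A rational function of one variable which is bounded on
the circle has no pole there. So each rank-one factor, and hence $\cR_{Q|P}$, is
regular and unitary on all of $X_u$.

\subsection{The Weyl group and its central extension}\label{ss:W}
Let $\cW$ be the finite group of pairs $g=(w,\eta)$, with $w\in N_G(M)/M$ and
$\eta\in X$, such that ${}^w\sigma\cong\sigma\otimes\eta$. Comparing central
characters shows that $\eta$ is unitary. The group $\cW$ acts faithfully on $X$
by $g\chi=\eta\cdot{}^w\chi$. For all $\chi,\chi'\in X$, the map $g\mapsto w$ is
a bijection
\begin{equation}\label{count}
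\{g\in\cW:g\chi'=\chi\}\longrightarrow
\{w\in N_G(M)/M:{}^w(\sigma\otimes\chi')\cong\sigma\otimes\chi\}.
\end{equation}

Consider the triples $(n,\eta,t)$, where $n\in N_K(M)$, $\eta\in X_u$, and $t$ is
a unitary operator such that $t\,\sigma(n^{-1}mn)=\eta(m)\sigma(m)\,t$ for all
$m\in M$. They form a group under
$(n,\eta,t)(n',\eta',t')=(nn',\eta\cdot{}^n\eta',tt')$. Its quotient by the
triples $(m,1,\sigma(m))$, $m\in M\cap K$, is a central extension $\widehat\cW$
of $\cW$ by $\T$. A triple over $g=(w,\eta)$ gives a unitary operator
\begin{equation}\label{transl}
I_P\to I_{wPw^{-1}},\qquad\varphi\mapsto t\,\varphi(n^{-1}\,\cdot\,).
\end{equation}
It does not depend on $\chi$, and intertwines $I_P(\sigma\otimes\chi)$ with
$I_{wPw^{-1}}(\sigma\otimes g\chi)$. These operators compose according to the
group law of $\widehat\cW$. We have $j_{w\alpha}\circ g=j_\alpha$, and
$z_{w\alpha}\circ g$ is a multiple of $z_\alpha$ by a scalar of modulus one. By
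uniqueness, $r_{w\alpha}\circ g=r_\alpha$. Hence the operators \eqref{transl}
are compatible with the $\cR_{Q|P}$.

\subsection{Gluing the positive chambers}
\begin{prop}\label{bundle}
For each $U$ there is a $\widehat\cW$-equivariant algebraic vector bundle $\cE^U$
on $X$, with a commuting action of $\cH(G)^U$. On a Zariski neighbourhood of
$X_P^+$ it is the family $I_P(\sigma\otimes\chi)^U$, and the transition functions
are the $\cR_{Q|P}$. The Fourier transform identifies
\[ \cJ(G,\Theta)^U,\qquad\cS(G,\Theta)^U,\qquad C^*_r(G,\Theta)^U \]
with the $\cW$-invariant sections of $\End\cE^U$ that are, respectively, regular
on $X$, smooth on $X_u$, and continuous on $X_u$.
\end{prop}

\begin{proof}
Let $S_\alpha\subset\C^\times$ be the set of values of $z_\alpha$ at which some
$\cR_{Q|P}$, with $P,Q$ adjacent along $\pm\alpha$, has a pole on $I_P^U$. This
set is finite and misses the unit circle. Remove from $X$ the hypersurfaces
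$z_\alpha=c$, for $\alpha\in\Sigma(P)$, $c\in S_\alpha$ and $|c|>1$. What remains
is a Zariski open set $X_P\supset X_P^+$.

If $\chi\in X_P\cap X_Q$ and $\alpha\in\Sigma(P)\setminus\Sigma(Q)$, then
$-\alpha\in\Sigma(Q)$, so $z_\alpha(\chi)\notin S_\alpha$. Factoring along a
minimal gallery shows that $\cR_{Q|P}$ and its inverse are regular on
$X_P\cap X_Q$. We can therefore glue the bundles $X_P\times I_P^U$. Since
$gX_P^+=X^+_{wPw^{-1}}$, the operators \eqref{transl} define an algebraic action
of $\widehat\cW$ on the result.

Over $X_u$ we have the usual Hermitian bundle of induced representations. The
statements on $\cS$ and $C^*_r$ are thus the Plancherel isomorphisms of
Harish-Chandra \cite[VII.2.5, VIII.1.1]{Wald} and Plymen
\cite[Theorem 2.5]{Plymen}. As $X_u$ is Zariski dense, the rational extensions in
the definition of $\cJ(G)$ are the expressions, in the various charts, of a
single invariant rational section of $\End\cE^U$. That section is regular on $X$
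if and only if its expression in the chart $P$ is regular on $X_P^+$ for every
$P$.
\end{proof}

For a description of $\cJ(G,\Theta)$ by the same pole conditions, see
\cite[\S4]{Suzuki}.

\section{$R$-groups and an affine Weyl group}\label{sec:R}

\subsection{The Knapp--Stein theory}
Let $\chi\in X_u$ and $\tau=\sigma\otimes\chi$. By \eqref{count}, the stabilizer
$\cW_\chi$ is the stabilizer $W_\tau$ of $\tau$ in $N_G(M)/M$. It acts
projectively on $I_P(\tau)$ by normalized intertwining operators. We need two
results of Harish-Chandra and Silberger (\cite{Silb}; see also
\cite[\S2]{Arthur}).
\begin{enumerate}
\item[(R1)] If $\mu_\alpha(\chi)=0$, then $W_\tau$ contains the orthogonal
reflection $s_\alpha$, and $s_\alpha$ acts on $I_P(\tau)$ by a scalar.
\item[(R2)] Let $W'_\tau$ be generated by these reflections. The operators
attached to a set of representatives of $W_\tau/W'_\tau$ form a basis of
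$\End_G(I_P(\tau))$.
\end{enumerate}

\subsection{Mirrors}
Put $V=i\fa_M^*$. Then $X_u=V/\Lambda$ and $X=V_\C/\Lambda$ for a lattice
$\Lambda$. Let $\cW^e$ be the group of all affine isometries of $V$ that lift
elements of $\cW$. It is an extension of $\cW$ by $\Lambda$, and it acts on
$V_\C$. The pull-back $\widehat\cW^e$ of $\widehat\cW$ acts on the pull-back of
$\cE^U$ to $V_\C$, and contains a tautological copy of $\Lambda$ as a normal
subgroup.

The zero set of $v\mapsto\mu_\alpha(\chi_v)$ in $V$ is a periodic, locally finite
union of hyperplanes orthogonal to $i\alpha$. Call these hyperplanes
\emph{mirrors}. They are permuted by $\cW^e$. By (R1), the reflection
$s_{\mathsf h}$ in a mirror $\mathsf h$ lies in $\cW^e$. These reflections
generate a normal subgroup $\Wa$.

By \cite[V, \S3]{Bourbaki}, $\Wa$ acts simply transitively on the chambers cut
out by the mirrors, a closed chamber is a strict fundamental domain, and the
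reflections in its walls are Coxeter generators. Also, the stabilizer of
$v\in V$ is generated by the reflections in the mirrors through $v$; so it is
$W'_{\sigma\otimes\chi_v}$. Writing $\Gamma$ for the stabilizer of a chamber, we
get
\[ \cW^e=\Wa\rtimes\Gamma . \]

A representation of a central extension by $\T$ is called \emph{genuine} if $\T$
acts through the identity character.

\begin{prop}\label{lift}
The group $\Wa$ lifts to a normal subgroup of $\widehat\cW^e$, independently of
$U$, so that the following hold for every $z\in V_\C$ and every small $U$.
\begin{enumerate}[\rm(i)]
\item The stabilizer $(\Wa)_z$ acts trivially on the fibre $\cE^U_z$.
\item Every genuine irreducible representation of $\widehat\cW^e_z/(\Wa)_z$
occurs in $\cE^U_z$.
\item If $G$ is not compact modulo its centre, the multiplicities in {\rm(ii)}
tend to infinity as $U$ shrinks.
\end{enumerate}
\end{prop}

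\begin{proof}
By (R1), a lift of $s_{\mathsf h}$ acts on the fibres over $\mathsf h$ through a
continuous scalar function. The square of the lift lies in $\T$, so this function
has constant square. It is therefore constant. Thus $s_{\mathsf h}$ has a unique
lift $\hat s_{\mathsf h}$ that acts trivially over $\mathsf h$. We have
$\hat s_{\mathsf h}^2=1$ and
$\hat g\hat s_{\mathsf h}\hat g^{-1}=\hat s_{g\mathsf h}$. If
$s_{\mathsf h}s_{\mathsf h'}$ has finite order $m$, the two mirrors meet. Then
$(\hat s_{\mathsf h}\hat s_{\mathsf h'})^m$ is an element of $\T$ acting
trivially on some fibre, so it equals $1$. The Coxeter presentation now gives a
splitting over $\Wa$. It sends every $s_{\mathsf h}$ to $\hat s_{\mathsf h}$, and
its image is normal.

Suppose first that $z=v\in V$. Then (i) holds by construction. By (R2), the
commutant of $I_P(\sigma\otimes\chi_v)$ is the twisted group algebra of
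$\cW^e_v/(\Wa)_v$. So every genuine irreducible representation occurs, and its
multiplicity space is an irreducible tempered representation of $G$. Since $U$ is
small, (ii) follows. For (iii) we need these tempered representations to be
infinite-dimensional. A finite-dimensional smooth representation is trivial on
the unipotent radical of a proper parabolic subgroup. If it is unitary, its
Jacquet module then violates Casselman's criterion for temperedness.

In general write $z=v+\nu$ with $v\in V$ and $\nu\in\fa_M^*$. The compact group
$\widehat\cW^e_z$ fixes $v$ and the whole segment from $v$ to $z$. Its
representations on the fibres along that segment vary continuously, so they are
all isomorphic. Thus $\cE^U_z$ is the restriction of $\cE_v^U$, which gives (i).
Finally $\widehat\cW^e_z/(\Wa)_z$ is a subgroup of finite index in
$\widehat\cW^e_v/(\Wa)_v$. By Frobenius reciprocity, each genuine irreducible
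representation of the former occurs in one of the latter. This gives (ii) and
(iii).
\end{proof}

\subsection{Construction of $Y$, $R$ and $\kappa$}\label{ss:Y}
Let $V_1\subset V$ be spanned by the normals to the mirrors, and let $V_0$ be its
orthogonal complement. The group $\cW^e$ acts diagonally on $V_1\oplus V_0$. Let
$W_1$ be the group of linear parts of $\Wa$, and $L$ its group of translations.
Every mirror is parallel to other mirrors, so $L$ is a lattice in $V_1$. Since
$V_0=V^{W_1}$, the group $\Lambda_0=\Lambda\cap V_0$ is a lattice in $V_0$. It is
contained in $\Gamma$ and centralizes $\Wa$.

The subgroup $L\cap\Lambda$ has finite index in $L$. It has two lifts to
$\widehat\cW^e$, the tautological one and that of Proposition \ref{lift}. They
differ by a $\cW^e$-invariant character $\varepsilon$. As
$\sum_{w\in W_1}w=0$ on $V_1$, we have $\varepsilon^{|W_1|}=1$. So
$\Lambda_1=\ker\varepsilon$ is a lattice in $V_1$, normal in $\cW^e$. Define
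\[ X^\sharp=V_\C/(\Lambda_1\oplus\Lambda_0),\qquad W'=\Wa/\Lambda_1,\qquad
R=\Gamma/\Lambda_0,\qquad Y=X^\sharp/W'. \]
Then $X^\sharp\to X$ is a finite covering, say of degree $d$. The finite group
$W'\rtimes R=\cW^e/(\Lambda_1\oplus\Lambda_0)$ acts faithfully on $X^\sharp$,
and
\begin{equation}\label{orders}
|W'|\,|R|=d\,|\cW| .
\end{equation}
By the choice of $\Lambda_1$, the group
$\widehat\cW^e/(\Lambda_1\oplus\Lambda_0)$ has the form $W'\rtimes\widehat R$,
where $\widehat R$ is a central extension of $R$ by $\T$. It acts on the
pull-back of $\cE^U$ to $X^\sharp$. Choose lifts $\hat g\in\widehat R$ of the
elements $g\in R$, with $\hat1=1$, and define $\kappa$ by
$\widehat{gh}=\kappa(g,h)\,\hat g\hat h$.

Let $T=V_{0,\C}/\Lambda_0$, and let $Y_u$ be the image of $V$ in $Y$. A function
on $Y_u$ is called smooth if its pull-back to $V$ is smooth.

\begin{lemm}\label{smooth}
We have $Y\cong\C^r\times T$ with $r=\dim V_1$, and $R$ acts on $\C^r$ by
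monomial matrices. Also $Y_u\cong\mathbf a\times T_u$, where $\mathbf a$ is a
product of simplices on which $R$ acts by isometries.
\end{lemm}

\begin{proof}
Clearly $Y=(V_{1,\C}/\Wa)\times T$. Take a special point as origin of $V_1$. Then
$\Wa=L\rtimes W_1$ is the affine Weyl group of a reduced root system with coroot
lattice $L$ \cite[VI, \S2.5]{Bourbaki}. The characters of the torus
$V_{1,\C}/L$ form the weight lattice. By \cite[VI, \S3.4]{Bourbaki}, the
$W_1$-invariant regular functions on this torus form a polynomial ring in the
sums $x_j=\sum_{\varpi\in W_1\varpi_j}e^{2\pi i\varpi}$, where the $\varpi_j$ are
the fundamental weights.

An element $\gamma\in\Gamma$ acts on $V_1$ by a map $v\mapsto uv+b$ that
normalizes $\Wa$. So $u$ preserves the weight lattice and permutes the Weyl
chambers; hence it permutes the orbits $W_1\varpi_j$. Also $b-wb\in L$ for all
$w\in W_1$, so $e^{2\pi i\varpi(b)}$ is constant on each orbit. Therefore
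$x_j\circ\gamma$ is a scalar multiple of some $x_k$.

Finally, the closed chamber preserved by $\Gamma$ is $\mathbf a\times V_0$, where
$\mathbf a$ is a closed alcove in $V_1$. It is a strict fundamental domain for
$\Wa$, which gives the description of $Y_u$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Descent}
Let $E=\Gamma(X,\cE^U)$, and define
\[ \Delta^U=\big(E\otimes_{\C[X]}\C[X^\sharp]\big)^{W'} . \]
This is a finitely generated $\C[Y]$-module. The algebra $B$ is generated by
$\C[Y]$ and elements $u_g$, $g\in R$, with $u_gf=g(f)u_g$ and
$u_gu_h=\kappa(g,h)u_{gh}$. The rule $s\cdot u_g=\hat g^{-1}s$ makes $\Delta^U$ a
right $B$-module, and this action commutes with $\cH(G)^U$. The first half of the
next lemma is a case of Kempf's descent lemma.

\begin{lemm}\label{descent}
The $\C[Y]$-module $\Delta^U$ is projective, and
\begin{equation}\label{basechange}
\Delta^U\otimes_{\C[Y]}\C[X^\sharp]\cong E\otimes_{\C[X]}\C[X^\sharp].
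\end{equation}
If $U$ is small, $\Delta^U$ is a projective generator over $B$.
\end{lemm}

\begin{proof}
Let $x\in X^\sharp$ have image $y\in Y$. Choose sections over $X^\sharp$ that
give a basis of the fibre at $x$ and vanish at the other points of $W'x$. Sum
each of them over $W'$. Since $W'_x$ acts trivially on the fibre, the resulting
invariant sections still give a basis at $x$. They therefore form a frame over
the preimage of a neighbourhood of $y$. In an invariant frame, a section is
invariant exactly when its coefficients are. This proves the first assertions,
and identifies the fibre of $\Delta^U$ at $y$ with $\cE^U_x$.

Averaging over $R$ shows that a $B$-module is projective as soon as it is
projective over $\C[Y]$. By Clifford theory, a simple $B$-module $S$ is induced
from a point $y$ and a genuine irreducible representation $\rho$ of
$\widehat R_y$. If $z\in V_\C$ lies over $y$, then
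$\widehat R_y=\widehat\cW^e_z/(\Wa)_z$ and
\begin{equation}\label{mult}
\Hom_B(\Delta^U,S)=\Hom_{\widehat R_y}(\cE_z^U,\rho).
\end{equation}
This is nonzero by Proposition \ref{lift}(ii). A projective module that maps onto
every simple module is a generator.
\end{proof}

Since $Y$ is smooth, the same averaging shows that the Noetherian ring $B$ has
finite global dimension.

\subsection{The Morita equivalences}
The $\cW$-invariant sections of $\End\cE^U$ over $X$ are the
$(W'\rtimes R)$-invariant sections over $X^\sharp$. By Proposition \ref{bundle}
and \eqref{basechange},
\[ \cJ(G,\Theta)^U=
\big(\End_{\C[Y]}(\Delta^U)\otimes_{\C[Y]}\C[X^\sharp]\big)^{W'\rtimes R}
=\End_{\C[Y]}(\Delta^U)^R=\End_B(\Delta^U). \]
Now replace $\C[X^\sharp]$ by the smooth, or the continuous, functions on the
compact torus of $X^\sharp$. Their $W'$-invariants are $C^\infty(Y_u)$ and
$C(Y_u)$, so we obtain the other two isomorphisms in (a).

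In the continuous case, the invariant Hermitian metric gives
$\Delta^U\otimes_BB^0$ a $C(Y_u)$-valued inner product $\langle\ ,\ \rangle$. The
usual formula $\sum_g\langle s,\hat gs'\rangle u_g$ makes it a Hilbert
$B^0$-module, with the same notion of adjoint (see \cite[\S2]{CC}). This module
is full, being a generator. So the third isomorphism is a $*$-isomorphism and
gives a strong Morita equivalence. Each block is generated, as a (closed) ideal,
by its $U$-biinvariant corner, and (a) is proved.

\subsection{Stability}
Assume that $G$ is not compact modulo its centre. For $U'\subset U$ we have
$\Delta^{U'}=\Delta^U\oplus\Delta^{U,U'}$, where the second summand is the kernel
of averaging over $U$.

We claim that, given $U$, every finitely generated projective $B$-module $D$ is a
direct summand of $\Delta^{U,U'}$ for all sufficiently small $U'$. Among the
images of maps $\Delta^{U,U'}\to D$, for all $U'$, choose a maximal one $D'$.
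Suppose that $D/D'$ has a simple quotient $S$. By \eqref{mult} and Proposition
\ref{lift}(iii), some $\Delta^{U',U''}$ maps onto $S$. Lifting this map to $D$
enlarges $D'$, a contradiction. So $D'=D$, which proves the claim.

We now use Eilenberg's swindle. By the claim, we can choose inductively a
neighbourhood basis $U_1\supset U_2\supset\cdots$ of small subgroups, and
finitely generated projective modules $C_j,D_j$, such that
\[ C_1=\Delta^{U_1},\qquad C_j\oplus D_j\cong B^{n_j}\quad(n_j\ge1),\qquad
\Delta^{U_j,U_{j+1}}\cong D_j\oplus C_{j+1}. \]
Then $\Delta^{U_j}\subset B^{n_1+\dots+n_j}\subset\Delta^{U_{j+1}}$, as direct
summands with compatible complements. Hence
$\cJ(G,\Theta)=\bigcup_j\End_B(\Delta^{U_j})\cong M_\infty(B)$, and likewise over
$B^\infty$. Over $B^0$, polar decomposition makes the above isomorphisms unitary,
and completion gives $B^0\otimes\mathfrak K$. This proves (b).\qed

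\part{The Hecke algebra, and an example}

\section{Extensions between induced representations}

We fix $\fs$, a small $U$ and the algebra $H$, and identify representations in
$\fs$ with $H$-modules.

\subsection{Results used}
Besides the geometric lemma and Casselman's criterion \cite{Renard,Wald}, we use
the following.
\begin{enumerate}
\item[(H1)] The centre $Z$ of $H$ is the ring of regular functions on the variety
of cuspidal supports in $\fs$. The algebra $H$ is finite over $Z$ and has finite
global dimension \cite{Bern,Renard}.
\item[(H2)] The exact functor $I_P$ has exact left adjoint $r_P$ and exact right
adjoint $r_{\bar P}$, where $\bar P$ is opposite to $P$ \cite{Bern,Renard}.
\item[(H3)] Let $\sigma$ be a discrete series representation of $M$ and $\rho$ an
irreducible tempered one, with the same character on $A_M$. Then
$\Ext^k(\sigma,\rho)=0$ for $k>0$, in the category of smooth representations on
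which $A_M$ acts by that character \cite[Theorem 41]{Meyer}. (Meyer fixes a
character of the connected centre, which is compact modulo $A_M$.)
\item[(H4)] A standard module $I_Q(\tau\otimes\chi_\nu)$, with $\tau$ irreducible
tempered and $\nu$ real and strictly positive for $Q$, has a unique irreducible
quotient. This quotient has multiplicity one, and every irreducible
representation arises in this way. The other composition factors are the
quotients of standard modules with strictly smaller $\|\nu\|$. See
\cite[XI.2]{BW} and \cite[VII.4]{Renard}.
\end{enumerate}

Let $\Theta$ lie over $\fs$. The map sending $\chi\in X$ to the cuspidal support
of $\sigma\otimes\chi$ is a finite morphism: it is a homomorphism of tori with
finite kernel, followed by a quotient by a finite group. So $B_\Theta$ and
$\Delta_\Theta=\Delta^U$ are finite over $Z$. In particular $\Delta_\Theta$ is
finitely generated over $H$.

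The exponent $\lambda$ defining $a(\Theta)$ is orthogonal to $\fa_M^*$, because
$\sigma$ has unitary central character. Let $(M',\sigma')$ represent a second
component $\Theta'$. If $\sigma\otimes\chi$ and $\sigma'\otimes\chi'$ have the
same cuspidal support in $G$, it follows that
\begin{equation}\label{pyth}
a(\Theta)^2+\|\re\chi\|^2=a(\Theta')^2+\|\re\chi'\|^2 .
\end{equation}

\subsection{A Jacquet module}
The following is a variant of the estimate behind the Langlands classification.

\begin{lemm}\label{jacquet}
Let $\chi\in X_P^+$ and $\chi'\in\cX(M')$ have real parts $\nu,\nu'$ with
$\|\nu'\|\le\|\nu\|$. Let $P'$ be any parabolic subgroup with Levi factor $M'$.
Let $\Pi$ be the direct summand of $r_{\bar P}I_{P'}(\sigma'\otimes\chi')$ on
which the exponents of $A_M$ have real part $\nu$.
\begin{enumerate}[\rm(i)]
\item If $\|\nu'\|<\|\nu\|$, then $\Pi=0$.
\item The composition factors of $\Pi\otimes\chi^{-1}$ are tempered.
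\item The multiplicity of $\sigma\otimes\chi$ in $\Pi$ is the number of cosets
$Mg\subset G$ such that $g$ carries $(M',\sigma'\otimes\chi')$ to
$(M,\sigma\otimes\chi)$.
\end{enumerate}
\end{lemm}

\begin{proof}
By the geometric lemma, the Jacquet module has a filtration with subquotients
\[ I^M_{M\cap{}^wP'}\Big(r^{{}^wM'}_{{}^wM'\cap\bar P}\
{}^w(\sigma'\otimes\chi')\Big), \]
where $w$ runs over Weyl group representatives of $\bar P\backslash G/P'$.
Suppose that the term $w$ contributes to $\Pi$. Then
$\nu=\mathrm{pr}(e+w\nu')$, where $\mathrm{pr}$ is the orthogonal projection onto
$\fa_M^*$ and $e$ is the real part of a central exponent of
$r_{{}^wM'\cap\bar P}({}^w\sigma')$.

If ${}^wM'\subset M$, then $e=0$. Otherwise, by Casselman's criterion for
square-integrability, $e$ is a nonempty combination, with strictly positive
coefficients, of roots in the unipotent radical of $\bar P$. In that case
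$\mathrm{pr}(e)\ne0$. In both cases $(\nu,e)\le0$, so
\[ \|\nu\|^2=(\nu,e)+(\nu,w\nu')\le(\nu,w\nu'). \]
It follows that $\|\nu-w\nu'\|^2\le\|\nu'\|^2-\|\nu\|^2\le0$. So $w\nu'=\nu$,
which proves (i). Then $\mathrm{pr}(e)=0$, and therefore ${}^wM'\subset M$.

The term $w$ is thus the twist by $\chi_\nu$ of a representation of $M$ induced
from a discrete series representation of ${}^wM'$. This proves (ii). Such an
induced representation has no discrete series constituent unless ${}^wM'=M$
\cite[III.4.1]{Wald}, and (iii) follows.
\end{proof}

\subsection{The dimension count}
\begin{prop}\label{key}
Assume that $a(\Theta')\ge a(\Theta)$, and let
$\pi=I_{P'}(\sigma'\otimes\chi')$ with $P'$ and $\chi'$ arbitrary. Then
$\Ext^k_H(\Delta_\Theta,\pi)$ vanishes, except when $k=0$ and $\Theta'=\Theta$.
In that case it has dimension $|R_\Theta|$.
\end{prop}

\begin{proof}
If $\Theta'=\Theta$ we may take $(M',\sigma')=(M,\sigma)$. We first study
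$E=\Gamma(X,\cE^U)$. The space $\Ext_H^k(E,\pi)$ is a finite-dimensional
$\C[X]$-module, so it is the sum of its localizations at the points $\chi\in X$.
Because of the action of $Z$, only those $\chi$ contribute for which
$\sigma\otimes\chi$ has the same cuspidal support as $\pi$. Fix such a $\chi$. By
\eqref{pyth} we have $\|\re\chi'\|\le\|\re\chi\|$.

Choose $P$ with $\chi\in X_P^+$. Let $M^1$ be the common kernel of the unramified
characters, so that $\C[X]=\C[M/M^1]$, and put
$E_P=I_P(\sigma\otimes\C[X])^U$. Both $E$ and $E_P$ are $H$-stable
$\C[X]$-lattices in the space of rational sections of $\cE^U$, and they agree
near $\chi$. So $hE\subset E_P$ and $hE_P\subset E$ for some $h\in\C[X]$ with
$h(\chi)\ne0$. Together with (H2), this gives
\begin{equation}\label{local}
\Ext^k_H(E,\pi)_\chi\cong\Ext^k_H(E_P,\pi)_\chi
\cong\Ext^k_M(\sigma\otimes\C[X],r_{\bar P}\pi)_\chi .
\end{equation}

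Put $F^k(\rho)=\Ext^k_M(\sigma\otimes\C[X],\rho)_\chi$. Let $\mathcal C$ be the
category of smooth representations of $M$ on which $A_M$ acts by the same
character as on $\sigma\otimes\chi$. The action of $A_M$ shows that
$F^k(\rho)=0$ for irreducible $\rho\notin\mathcal C$. We claim that
\[ F^k(\rho)=\Ext^k_{\mathcal C}(\sigma\otimes\chi,\rho)\qquad
\text{for }\rho\in\mathcal C. \]
The largest quotient of $\sigma\otimes\C[X]$ in $\mathcal C$ is the direct sum of
the finitely many $\sigma\otimes\chi''$ with $\chi''=\chi$ on $A_M$. This gives
the claim for $k=0$. Next, $\sigma\otimes\C[X]$ is compactly induced from the
open subgroup $M^1$, so
$\Ext_M^k(\sigma\otimes\C[X],\rho)=\Ext^k_{M^1}(\sigma,\rho)$. Restriction from
$\mathcal C$ to $M^1$ has an exact left adjoint: take the appropriate isotypic
part for the compact group $A_M\cap M^1$, extend it to $A_MM^1$, and induce.
Restriction therefore preserves injectives. So $F^k$ vanishes on the injectives
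of $\mathcal C$ for $k>0$, and the claim follows.

By Lemma \ref{jacquet}(ii), the composition factors of $r_{\bar P}\pi$ that lie
in $\mathcal C$ become tempered after twisting by $\chi^{-1}$. By (H3) and the
long exact sequences, \eqref{local} vanishes for $k>0$. For $k=0$ its dimension
is the multiplicity of $\sigma\otimes\chi$ in $r_{\bar P}\pi$. By Lemma
\ref{jacquet}(iii) and \eqref{count}, this multiplicity is $0$ if
$\Theta'\ne\Theta$, and is $\#\{g\in\cW:g\chi'=\chi\}$ if $\Theta'=\Theta$.
Summing over $\chi$, we find that $\Ext^k_H(E,\pi)$ has dimension $|\cW|$ if
$k=0$ and $\Theta'=\Theta$, and vanishes otherwise.

Finally, $\C[X^\sharp]$ is projective of rank $d$ over $\C[X]$. It is projective
of rank $|W'|$ over $\C[Y]$, because a finite surjective morphism of smooth
varieties is flat. So \eqref{basechange} gives
\[ |W'|\,\dim\Ext^k_H(\Delta_\Theta,\pi)=d\,\dim\Ext^k_H(E,\pi), \]
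and we conclude by \eqref{orders}.
\end{proof}

\section{Proofs of Theorem \ref{sod} and Corollary \ref{inv}}

By (H1) and finiteness over $Z$, the functor $\Psi_j=\RHom_H(\Delta_j,-)$ maps
$D^b(H)$ to $D^b(B_j)$. It is right adjoint to $\Phi_j$. For $y\in Y_j$ put
$B_j(y)=B_j\otimes_{\C[Y_j]}\C_y$. This is a semisimple $B_j$-module of dimension
$|R_j|$, and every simple module is a summand of some $B_j(y)$. By Lemma
\ref{descent},
\begin{equation}\label{fibre}
\Phi_j(B_j(y))=\Delta_j\otimes_{\C[Y_j]}\C_y\cong I_P(\sigma_j\otimes\chi)
\quad\text{with }\chi\in X_P^+,
\end{equation}
and every such pair $(P,\chi)$ arises from some $y$. By induction in stages, the
modules \eqref{fibre} are direct sums of standard modules. Every standard module
in $\fs$ is a summand of one of them, because every irreducible tempered
representation is a summand of one induced from the discrete series.

\subsection{Full faithfulness and semiorthogonality}
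Let $i\ge j$, and let $P_\bullet\to\Delta_i$ be a finite resolution by finitely
generated projective $H$-modules. Then $\Hom_H(P_\bullet,\Delta_j)$ is a bounded
complex of vector bundles on $Y_j$. Its fibre at $y$ computes
$\Ext^*_H(\Delta_i,\Phi_jB_j(y))$. A bounded complex of vector bundles is exact
if all its fibres are. So Proposition \ref{key} gives $\Psi_i\Phi_j(B_j)=0$ for
$i>j$.

For $i=j$, consider the augmented complex $B_j\to\Hom_H(P_\bullet,\Delta_j)$. On
the fibre at $y$, the augmentation is the unit map
\[ B_j(y)\longrightarrow\Hom_H\big(\Delta_j,\Delta_j\otimes_{B_j}B_j(y)\big). \]
This map is injective, because $\Delta_j$ is faithfully flat over $B_j$. By
Proposition \ref{key}, both sides have dimension $|R_j|$ and the higher Ext
groups vanish. So the augmented complex is exact, that is,
$B_j\cong\Psi_j\Phi_j(B_j)$.

Since $B_j$ has finite global dimension, it generates $D^b(B_j)$ under shifts,
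cones and direct summands. Hence $\Phi_j$ is fully faithful, and $\Psi_i\Phi_j=0$
for $i>j$.

\subsection{Generation}
Start from any object of $D^b(H)$, and take successively the cone of the counit
$\Phi_j\Psi_j\to\mathrm{id}$ for $j=n,\dots,1$. We reach an object $C$ killed by
every $\Psi_j$, and we must show that $C=0$.

We have $\RHom_H(\pi,C)=0$ for the modules $\pi$ in \eqref{fibre}, hence for all
standard modules. There are only finitely many irreducible representations with a
given cuspidal support. So (H4) and induction on $\|\nu\|$ give the same
vanishing for all irreducible $\pi$. Now let $\mathfrak m$ be a maximal ideal of
$Z$, and let $\mathsf K$ be the Koszul complex of $Z$ on a set of generators of
$\mathfrak m$. The complex $H\otimes_Z\mathsf K$ has finite-dimensional
cohomology, so
\[ \Hom_Z(\mathsf K,C)=\RHom_H(H\otimes_Z\mathsf K,C)=0 . \]
Nakayama's lemma, applied to the top cohomology of $C_{\mathfrak m}$, shows that
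$C_{\mathfrak m}=0$. As $\mathfrak m$ is arbitrary, $C=0$. This proves (a).

If $S$ is a simple $B_j$-module, then $\Phi_jS$ is indecomposable by full
faithfulness. Standard modules are indecomposable by (H4). The Krull--Schmidt
theorem, applied to \eqref{fibre}, shows that the $\Phi_jS$ are exactly the
standard modules. They are pairwise non-isomorphic by (a). This proves (b).

\subsection{The chain of ideals}
Let $S$ be a simple $B_j$-module. Write $\Phi_jS=I_Q(\tau\otimes\chi_\nu)$ and
put $\nabla(S)=I_{\bar Q}(\tau\otimes\chi_\nu)$. This module has the same
composition factors as $\Phi_jS$. It is a direct summand of some
$I_{\bar P}(\sigma_j\otimes\chi)$ with $\chi\in X_P^+$.

\begin{lemm}\label{costandard}
We have $\Psi_j\nabla(S)\cong S$, and $\Psi_i\nabla(S)=0$ for $i\ne j$.
\end{lemm}

\begin{proof}
By Proposition \ref{key}, $\Psi_j\nabla(S)$ is concentrated in degree $0$. It has
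the same class as $\Psi_j\Phi_jS=S$ in the Grothendieck group of
finite-dimensional modules, so it is isomorphic to $S$. Proposition \ref{key}
also settles the case $i\ne j$, $a(\Theta_i)\le a(\Theta_j)$.

Suppose that $a(\Theta_i)>a(\Theta_j)$. For any $P'$ and $\chi'$, (H2) gives
\[ \Ext^*_G\big(I_{P'}(\sigma_i\otimes\chi'),I_{\bar P}(\sigma_j\otimes\chi)\big)
=\Ext^*_{M_j}\big(r_{\bar P}I_{P'}(\sigma_i\otimes\chi'),
\sigma_j\otimes\chi\big). \]
This vanishes if the cuspidal supports differ. If they agree, then
$\|\re\chi'\|<\|\re\chi\|$ by \eqref{pyth}, and it vanishes by Lemma
\ref{jacquet}(i). Thus $\RHom_{B_i}(B_i(y),\Psi_i\nabla(S))=0$ for all $y$. Since
$\Psi_i\nabla(S)$ has finite-dimensional cohomology, it is zero.
\end{proof}

By (a), there are morphisms $0=H_n\to\dots\to H_0=H$ in $D^b(H)$ such that the
cone of $H_j\to H_{j-1}$ is $\Phi_j(N_j)$ for some $N_j\in D^b(B_j)$. For every
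simple $B_j$-module $S$, Lemma \ref{costandard} gives
\[ \RHom_{B_j}(N_j,S)\cong\RHom_H(H,\nabla(S)), \]
which is concentrated in degree $0$. Complete at a maximal ideal of $Z$ and take
a minimal projective resolution of $N_j$. Its terms are detected by the groups
$\Ext^k_{B_j}(N_j,S)$, so it has a single term, in degree $0$. Hence $N_j$ is a
projective module.

By descending induction, the $H_j$ are modules and the maps $H_j\to H_{j-1}$ are
injective. So the $H_j$ are left ideals. Right multiplication by an element of
$H$ induces a map $H_j\to H/H_j$, which is zero by semiorthogonality. So they are
two-sided ideals. By full faithfulness, the right action of $H$ on
$H_{j-1}/H_j=\Phi_j(N_j)$ comes from a right action on $N_j$. This proves
(c).\qed

\subsection{Proof of Corollary \ref{inv}}
Let $\mathsf E$ be Hochschild homology, cyclic homology or algebraic $K$-theory.
Each is an additive invariant in the sense of \cite{Tab}. That is, it is
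functorial for the functors between categories of perfect complexes given by
complexes of bimodules, and it takes semiorthogonal decompositions to direct
sums. By Theorem \ref{sod}(a), the $\Phi_j$ induce an isomorphism
$\bigoplus_j\mathsf E(B_j)\to\mathsf E(H)$.

By Theorem \ref{main}, the part of $\cJ(G)^U$ over $\fs$ is
$J=\prod_j\End_{B_j}(\Delta_j)$. Under the Morita equivalence of $J$ with
$\prod_jB_j$, extension of scalars from $H$ to $J$ has components
\[ \Phi_j^*=\Hom_{B_j}(\Delta_j,B_j)\otimes^{\mathbb L}_H-, \]
which are the left adjoints of the $\Phi_j$. By Theorem \ref{sod}(a), the counit
$\Phi_j^*\Phi_j\to\mathrm{id}$ is an isomorphism, and $\Phi_j^*\Phi_i=0$ for
$i>j$. So the composite
\[ \bigoplus_j\mathsf E(B_j)\xrightarrow{\ \sim\ }\mathsf E(H)\longrightarrow
\mathsf E(J)=\bigoplus_j\mathsf E(B_j) \]
is unitriangular, and $\mathsf E(H)\to\mathsf E(J)$ is an isomorphism. Taking the
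direct limit over $U$ and the direct sum over $\fs$ proves the first assertion.

By Lemma \ref{smooth}, $B$ is graded by the degree in $x_1,\dots,x_r$, and its
degree-zero part is $\C[T]\rtimes_\kappa R$. The grading gives a homomorphism
$B\to B[t]$ which is the identity at $t=1$ and the projection to degree zero at
$t=0$. As $B$ is regular Noetherian, $K_*(B[t])=K_*(B)$ \cite{Quillen}. Hence
$K_*(B)=K_*(\C[T]\rtimes_\kappa R)$. Similarly, $\mathbf a$ contracts
$R$-equivariantly to its barycentre, so $B^0$ is homotopy equivalent to
$C(T_u)\rtimes_\kappa R$.\qed

\section{The blocks of symplectic groups}\label{sec:Sp}

Let $G=\mathrm{Sp}(2n,F)$. By \cite[\S6]{AA}, every $\Theta$ has a representative
\[ \sigma=\rho_1^{\otimes m_1}\otimes\dots\otimes\rho_k^{\otimes m_k}
\otimes\tau \]
of the following kind. The $\rho_i$ are discrete series representations of
general linear groups, and $\tau$ is one of a symplectic group. For $i\ne j$,
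$\rho_i$ is not an unramified twist of $\rho_j$ or of its dual. Each $\rho_i$ is
either self-dual or not a twist of its dual.

A self-dual $\rho_i$ has exactly two self-dual unramified twists $\rho'$, up to
equivalence. Let $e_i\in\{0,1,2\}$ be the number of those for which the
representation induced from $\rho'\otimes\tau$ is reducible. Put
$D=\C[x]\rtimes\Z/2\Z$, for the action $x\mapsto-x$.

\begin{prop}
The algebra $B_\Theta$ is Morita equivalent to the tensor product over $i$ of the
following algebras, where $m=m_i$ and $e=e_i$:
\[ \begin{cases}
\C[x_1,\dots,x_{m-1},t^{\pm1}]&\text{if $\rho_i$ is not self-dual},\\
\C[x_1,\dots,x_{m-e}]\otimes D^{\otimes e}
&\text{if $\rho_i$ is self-dual and $e\le m$},\\
\C[t^{\pm1}]\rtimes\Z/2\Z,\quad t\mapsto t^{-1},
&\text{if $\rho_i$ is self-dual and $(m,e)=(1,2)$}.
\end{cases} \]
\end{prop}

\begin{proof}
Write $V=\bigoplus_i\mathbb R^{m_i}$, scaling each coordinate so that the twists
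fixing $\rho_i$ correspond to $\Z$. The Weyl groups and the zeros of the
$\mu_\alpha$ were determined by Goldberg \cite{Gold}; see \cite[\S\S6--7]{AA}.
The group $\cW^e$ and the mirror arrangement are products over $i$, and we look
at one factor.

If $\rho_i$ is not self-dual, then $\cW^e=\Z^m\rtimes\mathfrak S_m$ and the
mirrors are given by $v_a-v_b\in\Z$. So $\Gamma\cong\Z$, and $R$ acts freely on
$Y$ with quotient $(\C^\times)^m/\mathfrak S_m=\C^{m-1}\times\C^\times$.

If $\rho_i$ is self-dual, then $\cW^e$ is the affine Weyl group of type
$\widetilde C_m$, with alcove $\frac12>v_1>\dots>v_m>0$. The mirrors are given by
$v_a\pm v_b\in\Z$ for $a\ne b$, and by $v_a\in c+\Z$ for those
$c\in\{0,\frac12\}$ whose twist $\rho'$ gives an irreducible induced
representation. So exactly $e$ of the two walls $v_m=0$ and $v_1=\frac12$ are not
mirrors. The reflections in these $e$ walls preserve the chamber containing the
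alcove, and together with $\Wa$ they generate $\cW^e$. They therefore generate
$\Gamma$.

If $e\le m$, then $V_0=0$ and $R=\Gamma=(\Z/2\Z)^e$. This group acts faithfully
and linearly on $Y=\C^m$, and each generator fixes a hypersurface. So the
generators change the signs of $e$ different coordinates in a suitable basis. If
$(m,e)=(1,2)$, there is no mirror and $\Gamma$ is infinite dihedral. The
translations in $R$ then act freely on $Y=T$, with quotient $\C^\times$, and the
remaining involution is inversion.

It remains to remove the cocycle. The full group $\Gamma$ is a direct product of
copies of $\Z$, $\Z/2\Z$ and $\Z/2\Z*\Z/2\Z$. Different factors are represented
by triples $(n,\eta,t)$, as in \S\ref{ss:W}, that involve disjoint sets of
general linear factors of $M$. Their lifts therefore commute. Lift each
generating involution to an involution. Lift the generator of each factor $\Z$ so
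as to agree with the tautological lift on $\Z\cap\Lambda_0$. This splits the
extension of $\Gamma$.

On a dihedral factor, this splitting differs from the tautological lift of
$\Lambda_0$ by an invariant character, which has order at most $2$. All of Part I
remains valid with $2\Lambda_0$ in place of $\Lambda_0$, so this replacement does
not change the Morita class of $B_\Theta$. After it, $\kappa$ is trivial.
Dividing by the normal subgroups of $R$ that were seen to act freely gives the
stated algebras.
\end{proof}

For the unramified principal series we have $k=1$, $\rho_1=1$ and $m_1=n$. Among
the two self-dual unramified characters, only the nontrivial one induces
reducibly to $\mathrm{SL}(2,F)$. So $e_1=1$, and we obtain the example given in
the Introduction.

\end{document}
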